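\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,booktabs,fullpage,hyperref}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}\newcommand{\Z}{\mathbb Z}\newcommand{\one}{\mathbf 1}
\newcommand{\TT}{\mathcal{TT}_3}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Fib}{Fib}\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Vect}{Vec}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
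\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Generators of dimension less than 2]{All fusion categories $\otimes$-generated by an object of Frobenius-Perron dimension less than 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the fusion categories that are $\otimes$-generated by an object of Frobenius-Perron dimension less than 2. We assume nothing about the adjoint subcategory, and no unitary or pivotal structure. This removes the hypothesis from a theorem of Edie-Michell.

Most of the categories are built from categories of $ADE$ type, from the $2D2$ subfactor, or from quadratic spaces over $\mathbb F_2$ and $\mathbb F_3$. Up to Galois conjugation there is exactly one further building block, which appears to be new. It is a unitary fusion category of rank 72, generated by an object of dimension $2\cos(\pi/12)$, in which two copies of the even part of $E_6$ satisfy a braid relation.
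\end{abstract}

\maketitle

\section{Introduction}

One way to explore fusion categories is to bound the dimension of a generating object. The first natural bound is 2. Below it, a self-dual generator leads to the $ADET$ classification, which is familiar from subfactors of index less than 4. A generator $X$ that is not self-dual is harder to handle. The objects $X\otimes X^*$ and $X^*\otimes X$ each generate the even part of a category of $ADE$ type, but the relative position of these two subcategories is unknown. We call the Dynkin diagram that occurs the \emph{type} of $X$.

Building on an argument of Morrison and Snyder, Edie-Michell \cite{EM1} classified such categories $\cC$ under the hypothesis $\Ad(\cC)=\langle X\otimes X^*\rangle$. He asked for the classification without this hypothesis, and expected it to contain new categories. In \cite{EM2} he treated unitary categories of type $A_4$, using results of Liu \cite{Liu} and Izumi--Morrison--Penneys \cite{IMP}. The answer there consists of wreath products of the Fibonacci category $\Fib$ and of the dual even part $\TT$ of the $2D2$ subfactor. He and Liu \cite{HL1,HL2} recently gave an independent proof for type $A_4$ which does not need unitarity.

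In this paper we treat all types. The category $\cC$ is a cyclic extension of $\Ad(\cC)$, and $X$ lies in a graded piece $\cC_1$, which is an invertible bimodule over $\Ad(\cC)$. We call $(\Ad(\cC),\cC_1)$ the \emph{pair} of $\cC$. By \cite{ENO3}, up to twisting the associator, $\cC$ is recovered from its pair, its grading group $\Z_M$, and a point of a torsor over $H^2(\Z_M,\Inv\cZ(\Ad(\cC)))$. So the problem is to find the pairs.

\begin{theorem}\label{thm:main}
Let $\cC$ be a fusion category $\otimes$-generated by an object $X$ of Frobenius-Perron dimension less than 2. Then, up to Galois conjugation, the pair of $\cC$ is as follows.
\begin{center}\upshape\small
\begin{tabular}{l|l}
\toprule
Type of $X$ & Pair\\
\midrule
$A_2$ & $(\Vect,\Vect)$\\
$A_3$, $D_4$ & a linear pair over $\mathbb F_2$, respectively $\mathbb F_3$\\
$A_4$ & a wreath power of $(\Fib,\Fib)$ or of a $\TT$ pair\\
$A_5$ & an equivariant linear pair\\
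$D_6$ & a permutation pair\\
$A_n$ $(n\ge6)$, $D_{2n}$ $(n\ge4)$, $E_8$ & a pointed quotient of a wreath power of an $ADE$ pair\\
$E_6$ & a pointed quotient of a wreath power of an $ADE$ pair,\\
 & \quad or of the pair of the category $\cX$ below\\
\bottomrule
\end{tabular}
\end{center}
Conversely, every pair in the table is the pair of a fusion category $\otimes$-generated by an object of dimension less than 2.
\end{theorem}

The terms in the table are explained in Definitions~\ref{def:ops} and~\ref{def:pairs}. The last row contains the main surprise.

\begin{theorem}\label{thm:X}
There is a unitary fusion category $\cX$ of rank $72$, with universal grading group $\Z_6$, which is $\otimes$-generated by an object of dimension $2\cos(\pi/12)$. The category $\Ad(\cX)$ has non-commutative fusion rules. Its twelve simple objects have dimensions
\[1\ (\times4),\qquad 1+\sqrt3\ (\times4),\qquad 4+2\sqrt3\ (\times2),\qquad 5+3\sqrt3\ (\times2).\]
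\end{theorem}

We know of no earlier appearance of $\cX$, and of no construction of it from quantum groups. The categories in \cite{EM1} are those whose pair is an $ADE$ pair. We do not determine when two choices of parameters in Theorem~\ref{thm:main} give equivalent categories.

Several of our tools have precedents. The study of a shortest relation comes from \cite{Liu,IMP}. Lemma~\ref{lem:cox} is a version, relative to a group of invertible objects, of the Coxeter rigidity theorem of \cite{HL2}. Using formal codegrees to restrict a dihedral group is an idea of \cite{HL1}, although for $E_6$ it leaves two cases that need another argument. That argument uses the fermionic view of $E_6$ from \cite{ALW}. Our construction of $\cX$ takes place in a variant of a graph planar algebra \cite{Jones}.

The paper is organised as follows. Section~\ref{sec:prelim} sets up pairs and our main tool, which we call a bridge. Section~\ref{sec:class} deals with every type except $E_6$. Section~\ref{sec:E6} reduces type $E_6$ to one possible exception, and Section~\ref{sec:X} shows that this exception exists and is unique. Section~\ref{sec:proof} assembles the proofs of the two theorems.

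It would be interesting to compute the modular data of $\cZ(\Ad(\cX))$, and to see whether Section~\ref{sec:X} extends to other near-group categories.

\section{Preliminaries}\label{sec:prelim}

We work over $\mathbb C$. We omit the symbol $\otimes$, and write $+$ for $\oplus$ and $\subset$ for ``is a summand of''. We write $d(\cdot)$ for the Frobenius-Perron dimension of an object or a category, and $\langle x,y\rangle=\dim\Hom(x,y)$. Angle brackets also denote a generated subcategory or group.

For a fusion subcategory $\cP$ and an object $w$, let $\cP w$ be the category of summands of the objects $pw$ with $p\in\cP$. A \emph{half-braiding} of $N$ with $\cP$ is an isomorphism $Np\to pN$ that is natural and multiplicative in $p\in\cP$. The \emph{stabiliser} of $w$ is the group of invertible objects $h$ with $hw\cong w$.

\subsection{Graded categories and pairs}

A \emph{pair} $(\cD,\cM)$ is a fusion category with an invertible bimodule. Equivalently, it is the $\Z$-graded tensor category $\bigoplus_n\cM^{\boxtimes_\cD n}$. We compute in this category, and write $K$ for its Grothendieck ring. An object $X\in\cM$ \emph{generates} the pair if $X$ and $X^*$ generate this category.

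If a simple object $X$ generates a fusion category, then it generates the pair of that category. Conversely, by \cite{ENO3} a pair has $\Z_M$-graded extensions for all sufficiently divisible $M$. If $X$ generates the pair, then it generates each of these extensions, and their adjoint subcategory is $\cD$.

Write $\bar z$ for the object of $\cD$ underlying $z\in\cZ(\cD)$. The bimodule $\cM$ corresponds to a braided auto-equivalence $\gamma$ of $\cZ(\cD)$, with isomorphisms $\overline{\gamma z}\,y\cong y\,\bar z$ for $y\in\cM$ \cite{ENO3}.

\begin{lemma}\label{lem:gen}
Let a simple object $X$ generate $(\cD,\cM)$.
\begin{enumerate}
\item If a fusion subcategory $\cE\subseteq\cD$ contains $XX^*$ and $X^*X$, and $\cE X=X\cE$, then $\cE=\cD$.
\item If $z\in\Inv\cZ(\cD)$ and $\overline{\gamma^iz}\cong\one$ for all $i$, then $z\cong\one$. In particular, $\Inv\cZ(\cD)$ embeds in $\Inv\cD$ when $X$ has trivial stabiliser.
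\item For large $n$ the object $X^n$ contains every simple object of degree $n$, and $\langle X^n,X^n\rangle/d(X)^{2n}\to1/d(\cD)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the category $\cE$ contains every word of degree zero in $X$ and $X^*$. In (2), the objects $\gamma^iz$ cross $X$ by scalars and cross $X^*$ by the inverse scalars, so $z$ crosses every such word trivially. Part (3) is the Perron--Frobenius theorem for multiplication by $X$ in a cyclic extension. Indeed, the cyclic classes of this matrix form a grading, so they are the graded pieces.
\end{proof}

\begin{dfn}\label{def:ops}
The $m$-th \emph{wreath power} of $(\cE,\cN)$ is $(\cE^{\boxtimes m},\cN\boxtimes\cE^{\boxtimes(m-1)})$. Here factor $j\in\Z_m$ acts on the left on slot $j$, and on the right on slot $j+1$.

Let $\Lambda\in\cZ(\cD)$ be a connected \'etale algebra with an algebra isomorphism $\gamma\Lambda\cong\Lambda$. The categories of $\Lambda$-modules in $\cD$ and $\cM$ form a pair, called a \emph{quotient} of $(\cD,\cM)$. The quotient is \emph{pointed} if $\bar\Lambda$ is a sum of invertible objects.
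\end{dfn}

\begin{dfn}\label{def:pairs}\leavevmode
\begin{enumerate}
\item An \emph{$ADE$ pair} consists of the even and odd parts of a category of $ADE$ type, with the right action twisted by an auto-equivalence. A \emph{$\TT$ pair} is $(\TT,\TT)$, twisted by an auto-equivalence that exchanges the two Fibonacci objects.
\item Recall that $\Ad(D_6)=\Fib^{\boxtimes2}$. A \emph{permutation pair} is $(\Fib^{\boxtimes N},D_6^{\rm odd}\boxtimes\Fib^{\boxtimes(N-2)})$, twisted by a permutation of the factors each of whose cycles meets $\{1,2\}$.
\item Let $V$ be a hyperbolic quadratic space over $\mathbb F_p$, with a Lagrangian subspace $L$. Let $\gamma\in O(V)$ satisfy $[L:L\cap\gamma L]=p$ and $\bigcap_i\gamma^iL=0$. The \emph{linear pair} is $(\Vect(V/L),\cM_\gamma)$, where $\cM_\gamma$ is the bimodule corresponding to $\gamma$.
\item In (3) let $p=3$. Let $G\le O(V)$ be an elementary abelian 2-group that is normalised by $\gamma$, preserves $L$, and acts non-trivially on $L/(L\cap\gamma L)$. Since $|G|$ is prime to 3, it acts canonically on $\Vect(V/L)$. It acts compatibly on $\cM_\gamma$, uniquely up to $H^2(G,\mathbb C^\times)$. We choose the action for which the $G$-fixed simple objects are equivariant. The equivariantization is an \emph{equivariant linear pair}.
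\end{enumerate}
\end{dfn}

\subsection{Fusion categories of $ADE$ type}

From now on $X$ generates $(\cD,\cM)$, and $1<d:=d(X)<2$. Put
\[Q=XX^*=\one+f,\quad Q'=X^*X=\one+f',\quad \cA=\langle f\rangle,\quad\cB=\langle f'\rangle,\quad Q_n=X^nX^{*n}.\]
By the argument of Morrison and Snyder \cite[Section 2]{EM1}, the Morita context $(\cA,\cA X,X^*\cA,\cB)$ consists of the even and odd parts of a category of $ADE$ type. This step of their argument does not use the hypothesis on $\Ad(\cC)$.

After a Galois conjugation, the squared norm of $X$ is $d^2$. Consider the pivotalization of a cyclic extension. There a lift of $X$ has dimension $d$, and no simple object has dimension larger than its Frobenius-Perron dimension \cite[Section 8]{ENO1}. So equality holds for every summand of every $X^n$. Thus \emph{we may and do assume that our categories are spherical with positive dimensions.}

A \emph{copy} is a subcategory of $\cD$ equivalent to $\cA$. A \emph{letter} is a simple object of dimension $\delta=d^2-1$ in a copy. We call the types $A_n$ $(n\ge6)$, $D_{2n}$ $(n\ge4)$ and $E_8$ \emph{generic}. The following facts are read off from the fusion rules.
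\begin{enumerate}
\item[(F1)] Every non-trivial simple summand of $Q$ generates $\cA$. In generic type, the same holds for $xx^*$ and $x^*x$ when $x$ is a letter of $\cA$.
\item[(F2)] In generic type $1<\delta/d<d$, and no simple object of $\cA X$ has dimension strictly between $1$ and $d$.
\item[(F3)] In generic type, and in types $A_4$ and $E_6$, the object $f$ is simple and $f\subset ff$. Moreover $fX\cong Xf'$ has a simple summand $Y$ such that every simple summand of $YX^*$ generates $\cA$.
\end{enumerate}
Every statement below has a mirror image, obtained by exchanging $X$ and $X^*$.

\subsection{Bridges}\label{sub:bridges}

Let $\cP,\cP'\subseteq\cD$ be fusion subcategories. An object $w$ is \emph{left $\cP$-free} if the part of $ww^*$ lying in $\cP$ is $\one$. Equivalently, $p\mapsto pw$ is fully faithful. Right freeness is defined similarly.

\begin{dfn}
The object $w$ is a \emph{bridge from $\cP$ to $\cP'$} if it is left $\cP$-free and right $\cP'$-free, and $\cP w=w\cP'$.
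\end{dfn}

A bridge gives a monoidal equivalence $\phi:\cP'\to\cP$ with multiplicative isomorphisms $\phi(a)w\cong wa$. We call $\phi$ \emph{transport}. In particular, $ww^*$ has a half-braiding with $\cP$.

In the other direction, suppose that $N$ has a half-braiding with $\cA$. Then $NQ$ is a $Q$-bimodule, so $NX\cong XN'$ for some $N'\in\cD$.

\begin{lemma}\label{lem:bridge}\leavevmode
\begin{enumerate}
\item Let $w$ be left $\cP$-free and right $\cP'$-free, where $\cP$ and $\cP'$ are copies. Suppose that $\langle bw,wa\rangle\ne0$ for simple objects $b\in\cP$ and $a\in\cP'$, one of which generates its copy. Then $w$ is a bridge.
\item Let $f$ be simple, and let $\cP$ be generated by objects $N$ with $NX\cong XN'$. If $f\notin\cP$ and $fX\notin\cP X$, then $X$ is a bridge from $\cP$ to the category generated by the $N'$. Under (F3), the first condition implies the second.
\end{enumerate}
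\end{lemma}
\begin{proof}
(1) The objects $bw$ and $wa$ are simple, and hence isomorphic. So one of $\cP w$ and $w\cP'$ contains the other, and they have the same rank.

(2) Let $\cP'$ be generated by the $N'$. Then $\cP X=X\cP'$, and $f'\notin\cP'$ because $Xf'\cong fX$. Finally, if $Y\subset pX$, then $p$ shares a summand with $YX^*$.
\end{proof}

We consider sequences whose entries are $X$, $X^*$ or, in generic type, letters. For an entry $x$, let $l(x)=\langle xx^*\rangle$ and $r(x)=\langle x^*x\rangle$. A sequence $(x_0,\dots,x_n)$ is \emph{reduced} if there are no $i<j$ such that $x_{i+1}\cdots x_{j-1}$ is a bridge from $r(x_i)$ to $l(x_j)$. For $j=i+1$, this asks that $r(x_i)\ne l(x_{i+1})$.

\begin{lemma}\label{lem:red}
If $(x_0,\dots,x_n)$ is reduced, then $x_1\cdots x_n$ is left $r(x_0)$-free, $x_0\cdots x_{n-1}$ is right $l(x_n)$-free, and $x_0\cdots x_n$ is simple.
\end{lemma}
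\begin{proof}
By induction $w=x_1\cdots x_{n-1}$ is free on both sides. If $wx_n$ is not left $r(x_0)$-free, then $\langle bw,wa\rangle\neq0$ for non-trivial simple objects $b\in r(x_0)$ and $a\subset x_nx_n^*$. By (F1) and Lemma~\ref{lem:bridge}, $w$ is then a bridge, which is excluded. The second claim is symmetric, and the third follows from the first.
\end{proof}

\begin{cor}\label{cor:k}
There is a $k\ge1$ such that $v=X^k$ is simple and $u=X^{k-1}$ is a bridge from $\cB$ to $\cA$. If $f$ is simple and not invertible, then $X^n$ has trivial stabiliser for $n\le k$. If the type is not generic, then $v$ commutes with $X$ and $X^*$ in $K$.
\end{cor}
\begin{proof}
Some power of $X$ is not simple. Take a shortest sequence $(X,\dots,X)$ that is not reduced, and let $k+1$ be its length.

We have $Q_n=\one+\sum_{i<n}X^ifX^{*i}$. For $i<k$ the object $X^if$ is simple, so it cannot contain $hX^i$ with $h$ invertible. This gives the second claim. In the non-generic types every equivalence $\cA\to\cB$ sends $Q$ to $Q'$. Hence $X^*v=Q'u\cong uQ=vX^*$.
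\end{proof}

\subsection{Recognising wreath powers}

In this subsection we assume (F3).

\begin{lemma}\label{lem:half}
Let $\cP$ be generated by some copies, none of which lies in the fusion subcategory $\cE$. Then every morphism in $\cE$ commutes with any half-braidings with $\cP$ on its source and target. In particular these half-braidings are unique. If they exist on generators of $\cE$, then the inclusions extend to a tensor functor $\cE\boxtimes\cP\to\cD$.
\end{lemma}
\begin{proof}
It suffices to treat one copy, which we identify with $\cA$, and a morphism $\one\to N$. The half-braiding preserves the part of $N$ lying in $\cA$, so assume $N\in\cZ(\cA)$. By Morita invariance of the centre, the half-braiding with $Q$ is a composite of isomorphisms $NX\to XN'$ and $N'X^*\to X^*N$, where $N'\in\cB$.

We have $f\not\subset N$. Also $f'\not\subset N'$, since otherwise $Y\subset NX$ and $N$ would generate $\cA$. Let $N_1$ and $N_1'$ be the $\one$-isotypic parts of $N$ and $N'$. Then the $X$-isotypic parts of $NX$ and $XN'$ are $N_1X$ and $XN_1'$, and similarly for $X^*$. So the half-braiding maps $N_1f$ to $fN_1$, by an invertible operator $\rho$ on $\Hom(\one,N)$. Since $f\subset ff$, we get $\rho^2=\rho$, and so $\rho=1$.
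\end{proof}

Suppose we are given fusion subcategories $\cE_0,\dots,\cE_{m-1}$, with $\cE_{m-1}=X^*\cE_0X$, such that $X$ is a bridge from $\cE_{j+1}$ to $\cE_j$. Transport identifies $\cE_{m-1}$ with $\cE_0$, so $(\cE_0,\cE_0X)$ is a pair. Suppose also that $\cE_0$ is generated by some copies, including $\cA$. We call these and their transports the \emph{generating copies}. Put $\cP_j=\langle\cE_1,\dots,\cE_j\rangle$.

\begin{prop}\label{prop:wreath}
Suppose that for $1\le j\le J$:
\begin{enumerate}
\item[(a)] $f\notin\cP_j$, and $\cE_0$ contains no generating copy of $\cP_j$;
\item[(b)] each generating copy of $\cE_0$ other than $\cA$ has a generator with a half-braiding with $\cP_j$.
\end{enumerate}
Then the transport functors $\cE_0\to\cE_j$ extend to a tensor functor $F_J:\cE_0^{\boxtimes(J+1)}\to\cD$. If $J=m-1$, then $F_J$ makes $(\cD,\cM)$ a quotient of the $m$-th wreath power of $(\cE_0,\cE_0X)$, with $\bar\Lambda=\sum_x\langle F_J(x),\one\rangle x$.
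\end{prop}
\begin{proof}
By Lemma~\ref{lem:bridge}, $X$ is a bridge from $\cP_j$ to $\langle\cE_0,\dots,\cE_{j-1}\rangle$, with transport $\phi$. So $Q$ has a half-braiding with $\cP_j$, and Lemma~\ref{lem:half} gives a functor $\cE_0\boxtimes\cP_j\to\cD$. We define $F_j$ by composing it with $\mathrm{id}\boxtimes\phi F_{j-1}$.

Let $F=F_{m-1}$. It is dominant by Lemma~\ref{lem:gen}(1). It sends the algebra $Q\boxtimes\one$ to $Q$, so it extends to the Morita contexts of these algebras. Let $F'$ be the induced functor between the second corners. It is the inclusion on $\cE_{m-1}=X^*\cE_0X$, and it is $\phi^{-1}F$ on the other factors. After the cyclic relabelling of the wreath power, $F$ and $F'$ therefore agree on each factor.

A tensor functor from a Deligne product is determined by its restrictions to the factors and by the half-braidings between their images. These half-braidings are unique by (a), transport and Lemma~\ref{lem:half}. So $F\cong F'$. A dominant tensor functor is the free module functor for a central \'etale algebra $\Lambda$ \cite{BN}, and $F\cong F'$ gives the isomorphism $\gamma\Lambda\cong\Lambda$.
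\end{proof}

\section{Classification of pairs not of type $E_6$}\label{sec:class}

In each type we start from the bridge $X^{k-1}$, and try to move objects across $X$ one step at a time. We begin with the easiest cases.

\subsection*{Pairs of type $A_3$ and $D_4$}

\begin{prop}\label{prop:linear}
A pair of type $A_3$ or $D_4$ is linear, with $p=2$ or $p=3$ respectively.
\end{prop}
\begin{proof}
Here $Q$ is a sum of $p=d^2$ invertible objects. For invertible $a\in\cA$ we have $va\cong X\phi(a)u\cong v$. Hence $\langle X^{n+1},X^{n+1}\rangle=p\langle X^n,X^n\rangle$ for $n\ge k$, and Lemma~\ref{lem:gen}(3) gives $d(\cD)=p^k$.

So $\cD$ has a non-trivial $\Z_p$-grading \cite[Theorem 8.28]{ENO1}. Thus the kernel $L$ of the forgetful map on $V=\Inv\cZ(\cD)$ is non-trivial. By Lemma~\ref{lem:gen}(2) we have $\bigcap\gamma^iL=0$. The objects underlying $\gamma L$ stabilise $X$, so they are exactly the invertible objects of $\cA$. In particular $[L:L\cap\gamma L]=p$. Likewise $\gamma^{-1}L$ gives $\cB$. By Lemma~\ref{lem:gen}(1), $V$ maps onto the simple objects of $\cD$. Hence $\cD$ is pointed, and $|V|=p^{2k}$, so $\cZ(\cD)$ is pointed too.

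The groups $L\cap\dots\cap\gamma^jL$ decrease by index $p$ until they vanish. If $z$ generates the last non-zero one, then $z,\gamma^{-1}z,\dots,\gamma^{1-k}z$ generate $L$. So $L$ has exponent $p$, and so does $V=\sum\gamma^iL$. Thus $V$ is a hyperbolic space over $\mathbb F_p$, and $(V,L,\gamma)$ determines the pair.
\end{proof}

\subsection*{Pairs of type $A_4$ and $D_6$}

We use two results of He and Liu on a fusion category generated by distinct copies of $\Fib$.
\begin{itemize}
\item Its fusion ring is the Hecke ring of a simply laced Coxeter system, and the category is determined by that system \cite[Corollaries 1.2 and 1.7]{HL2}. Its dimension is $\sum_w\varphi^{2\ell(w)}$, where $\varphi=(1+\sqrt5)/2$.
\item If auto-equivalences permute the generators transitively, then it is a Deligne power of $\Fib$ or of $\TT$, with its standard generators \cite[Section 1]{HL1}.
\end{itemize}

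\begin{prop}[\cite{EM2,HL1}]\label{prop:A4}
A pair of type $A_4$ is a wreath power of $(\Fib,\Fib)$ or of a $\TT$ pair.
\end{prop}
\begin{proof}
We have $X\cong fh$ with $h$ invertible, and $\cD$ is generated by the objects $h^jfh^{-j}$. So $\cD$ is a Deligne power whose factors $\cE_j=h^j\cE_0h^{-j}$ are permuted cyclically. Now apply Proposition~\ref{prop:wreath}.
\end{proof}

\begin{prop}\label{prop:D6}
A pair of type $D_6$ is a permutation pair.
\end{prop}
\begin{proof}
Write $f=\tau_1\tau_2$ and $f'=\tau_1'\tau_2'$ as products of Fibonacci objects. Then $\tau_iX\cong X\tau'_j$ for all $i,j$. It follows that $\tau_1'v=\tau_2'v$ and $v\tau'_1=v\tau'_2$. The sum $\tau'_1+\tau'_2$ is a polynomial in $f'$, so each $\tau'_i$ commutes with $v$. The same holds for each $\tau_i$. Let $\cF$ be the set of Fibonacci objects that commute with $v$.

For a fusion subcategory $\cE$, the part of $vv^*$ lying in $\cE$ is a separable subalgebra, of dimension
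\[d(v)^2\,d(\cE)\Big/\sum_{y\in\cE v\text{ simple}}d(y)^2.\]
This dimension divides $d(v)^2=(\sqrt5\varphi)^k$, because $v$ factors through the Morita context of the subalgebra. Hence, if $\cE'\subseteq\cE$ and $\cE'v=\cE v$, then $d(\cE)/d(\cE')$ divides a power of $\sqrt5$.

Suppose that $\tau\in\cF$ does not commute with $\tau_1'$, so that $\tau\tau_1'\tau=\tau_1'\tau\tau_1'$. On the span of $\langle\tau,\cB\rangle v$ the objects $\tau_1'$ and $\tau_2'$ act in the same way. If $\tau$ commutes with $\tau_2'$, then the braid relation forces $\tau$ to act there as $\tau_1'$. So $\langle\tau,\tau_1'\rangle v=\langle\tau_1'\rangle v$, and the ratio of dimensions is $4\varphi^2$. Otherwise $\langle\tau,\cB\rangle$ has Coxeter group $S_4$, and $\langle\tau,\cB\rangle v=\langle\tau,\tau_1'\rangle v$, with ratio $3\sqrt5\varphi^3$. Both are impossible. By symmetry, the set $\cF_0$ of members of $\cF$ that commute with all of $\cF$ contains each $\tau_i$ and $\tau_i'$.

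Let $\tau\in\cF\setminus\cB$. Then $\langle\tau,\cB\rangle=\Fib^{\boxtimes3}$, so $\langle\tau\rangle$ has half-braidings with $\cB$. Thus $X\tau\cong\tau^+X$ for a Fibonacci object $\tau^+\notin\cA$. The element $\tau^+Q=X\tau X^*=Q\tau^+$ commutes with $v$. The support idempotent of $Q$ is a polynomial in $Q$ without constant term, and it fixes $v$. So $\tau^+\in\cF$. It is uniquely determined, because $\tau^+f$ is simple.

The mirror construction is inverse to this one. Both preserve commutation, as they are tensor functors on the subcategory generated by two commuting objects. So $\langle\cF_0\rangle X=X\langle\cF_0\rangle$, and hence $\cD=\langle\cF_0\rangle=\Fib^{\boxtimes N}$.

As a left module, $\cM$ is the category of $Q$-modules. So it is $D_6^{\rm odd}\boxtimes\Fib^{\boxtimes(N-2)}$ twisted by an auto-equivalence. The auto-equivalences of $\Fib^{\boxtimes N}$ are the permutations, since $\Fib$ has no non-trivial ones and Lemma~\ref{lem:half} applies to copies of $\Fib$. By Lemma~\ref{lem:gen}(1), every cycle meets $\{1,2\}$.
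\end{proof}

\subsection*{Pairs of generic type}

A \emph{circuit} is a sequence that is not reduced, but whose proper consecutive subsequences are reduced. We write it as $(\cP|x_1,\dots,x_n|\cP')$, where $\cP=r(x_0)$ and $\cP'=l(x_{n+1})$. The two end entries may be replaced by letters of $\cP$ and $\cP'$.

\begin{lemma}\label{lem:short}
If $(\cP|X,x_2,\dots,x_n|\cP')$ is a circuit, and $X$ is a bridge from $\cP$ to a copy $\cP^-$, then $(\cP^-|x_2,\dots,x_n|\cP')$ is a circuit.
\end{lemma}
\begin{proof}
A shorter bridge starting at $\cP^-$ would combine with $X$ to give a shorter bridge starting at $\cP$, by Lemma~\ref{lem:red}. So $w=x_2\cdots x_n$ is free on both sides.

For a letter $y\in\cP'$ there is a letter $b\in\cP^-$ with $Xbw\cong Xwy$. Thus $bw\subset wy+f'wy$. The object $f'wy$ is simple by Lemma~\ref{lem:red}, and its dimension is too large. So $bw\cong wy$, and $w$ is a bridge.
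\end{proof}

\begin{lemma}\label{lem:descent}
Let $x$ be a letter. Let $(\cP|X,\dots,X,x|\cP')$ be a circuit with $j\ge0$ entries $X$, or the same with $X^*$ in place of $X$. Then $x$ is a bridge from $\cP'$ to $\cP'$.
\end{lemma}
\begin{proof}
We induct on $j$, for $X$ and $X^*$ together. Choose letters $b\in\cP$ and $y\in\cP'$ with $bX^jx\cong X^jxy$.

Let $j=0$. Then $x^*bx\cong x^*xy$ is not simple, so $b$ is a bridge from $\langle x\rangle$ to itself. Hence $xy\in\langle x\rangle b$, and so $y\in\langle x\rangle b$. Comparing dimensions gives $y\cong hb$ with $h$ invertible. Then $y^*y\cong b^*b$, and $\cP=\cP'$.

Let $j\ge1$. Then
\[X^*bX^jx\cong(\one+f')X^{j-1}xy\]
is not simple, so $(X^*,b,X,\dots,X,x)$ contains a circuit. This circuit must begin at the first entry, and $\cA\ne\cP$.

Suppose it is the whole sequence. Then $bX^jx\cong abX^j$ with $a\in\cA$, and $bX^j$ is left $\cA$-free. The simple summands of the displayed object are then the $ZbX^j$, where $Z\subset X^*a$ is simple. One of them is $X^{j-1}xy$. This gives $d(Z)=\delta/d$, contradicting (F2).

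So the circuit is $(\cA|b,X,\dots,X|\cA)$, with fewer than $j$ entries $X$. The inductive hypothesis, applied to the dual circuit, shows that $b$ is a bridge from $\cA$ to $\cA$. Thus the generator $bb^*$ of $\cP$ has a half-braiding with $\cA$. By Lemma~\ref{lem:bridge}(2), $X$ is a bridge from $\cP$ to a copy. Lemma~\ref{lem:short} now lowers $j$.
\end{proof}

\begin{cor}\label{cor:steps}
There are copies $\cA=\cA_0,\dots,\cA_{k-1}=\cB$ such that $X$ is a bridge from $\cA_{j+1}$ to $\cA_j$.
\end{cor}
\begin{proof}
Let $(\cP|X,\dots,X|\cA)$ be a circuit with $n\ge1$ entries $X$, and let $b\in\cP$ be a letter. Then $X^*bX^n\cong X^*X^na$ is not simple, so there is a circuit $(\cA|b,X,\dots,X|\cA)$. As in the last paragraph of the previous proof, $X$ is a bridge from $\cP$ to a copy, and the original circuit can be shortened. Start from $\cP=\cB$ and $n=k-1$.
\end{proof}

\begin{prop}\label{prop:generic}
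A pair of generic type is a pointed quotient of a wreath power of an $ADE$ pair.
\end{prop}
\begin{proof}
We apply Proposition~\ref{prop:wreath} with $\cE_j=\cA_j$ and $m=k$. Suppose that $F=F_{j-1}$ exists, where $j\le k-1$, and that its algebra is the sum over a group $H$ of invertible objects. No non-trivial element of $H$ is supported in a single factor.

Let $x$ be simple, with $s$ non-invertible factors and with stabiliser $H_x\le H$. Let $z\subset F(x)$ be simple. Then $d(z)\ge d(x)/|H_x|$, and $z=F(x)$ if $H_x$ is trivial.
\begin{itemize}
\item If $H_x$ is non-trivial, then $r\ge2$ factors of $x$ are the middle object of some $A_{4n+1}$. This object has dimension at least $2\varphi$, and $|H_x|\le2^{r-1}$. So $d(z)>3>\delta$.
\item If $H_x$ is trivial and $s\ge2$, then either $d(z)>3$, or the type is $E_8$ and $d(z)=\varphi^2\ne\delta$.
\item If $s=1$, then $z$ is not invertible and $zz^*$ lies in some $\cA_i$ with $i<j$.
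\end{itemize}
Since $f'\subset f'f'$ and $\cB\ne\cA_i$ for $i<j$, we conclude that $f'$ is not in the image of $F$. By the mirror image of Lemma~\ref{lem:bridge}(2), we get $f\notin\cP_j$. Hence $F_j$ exists.

If $\one\subset F_j(x_0\boxtimes x)$, then $x_0$ lies in the proper subcategory $\cA\cap\cP_j$ of $\cA$. If $x_0$ is invertible, then so is $x$, by the list above.

Otherwise the type is $E_8$, $x_0$ is its Fibonacci object $\tau$, and $x$ is $\tau$ in a single factor. Restricting to these two factors gives an \'etale algebra $\one+\tau\boxtimes\tau$ in $\cZ(\cA)^{\boxtimes2}$. By Lemma~\ref{lem:half}, the lift of $\tau$ to $\cZ(\cA)$ is unique and generates a braided Fibonacci category. So its twist $\theta$ has order 5, whereas the algebra requires $\theta^2=1$. This case therefore does not occur, and the induction continues.
\end{proof}

\subsection*{Pairs of type $A_5$}

Here $\cA=\Rep(S_3)$, $ff=\one+g+f$, and $fX=X+gX$. Let $g'\in\cB$ be the invertible object with $gX\cong Xg'$.

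An invertible object $h$ satisfies $hX^n\cong X^nh'$ for some invertible $h'$ exactly when $hQ_nh^{-1}\cong Q_n$ as algebras. For $n=1$, this says that $h$ normalises $\cA$. Put $g_0=g$ and $g_{-1}=g'$, and extend this \emph{chain} as far as possible in both directions by the rule
\[g_{n+1}X\cong Xg_n.\]
If the chain is infinite, then it is periodic. We will use the same notation in type $E_6$.

\begin{lemma}\label{lem:A5chain}
In type $A_5$ the chain is infinite.
\end{lemma}
\begin{proof}
Suppose that the chain is $g_{-a},\dots,g_b$. A product can be moved across $X$ as long as its factors can. By maximality, therefore,
\begin{equation}\label{eq:indep}
g_n\notin\langle g_i:i<n\rangle\quad\text{and}\quad g_n\notin\langle g_i:i>n\rangle .
\end{equation}
Since $g'u\cong ug$, we have $b\le k-2$.

We use a cancellation rule. If $XZ\cong XZ'$, with $Z'$ and $f'Z'$ simple, then $Z\cong Z'$. Indeed, $Z$ is simple and $Z\subset Z'+f'Z'$. The rule applies to $Z'=X^nh$ with $h$ invertible and $n<k$.

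Transport $\cA$ to the left and $\cB$ to the right across $X$ as often as possible. This gives copies $\cA=\cA_0,\dots,\cA_{m-1}$ and $\cB=\cA_{-1},\dots,\cA_{-m'}$, with letters $f_n$ and involutions $g_n$. For $n\le m$, the algebra $Q_n$ is the product of its subalgebras $\one+f_r$ with $0\le r<n$.

Suppose that a letter $y$ occurs in the summand $X^rfX^{*r}$ of $Q_k$. Then $yX^r\cong X^rf$ is simple, so $y\not\subset Q_r$, and $X^r$ is a bridge from $\langle y\rangle$ to $\cA$. In particular $y$ occurs only once in $Q_k$. We call $r$ its \emph{position}. Let $i$ be the least position with $i\ge m$. It exists because $f'$ has position $k-1$.

The object $g$ normalises the algebra $Q_k$, since $gv\cong vg$. It also commutes with $f_0,\dots,f_{m-1}$, since $f$ does. So it normalises $Q_n$ for $n\le m$, and cancellation gives $a\ge m$.

\emph{Step 1: $b\ge i$.} Otherwise there is a least $j$ with $b<j\le i$ such that $hX^j\cong X^jg$ for some invertible $h$. By cancellation and minimality, $h$ does not normalise $\cA$. It does normalise $Q_j$, and hence also the subalgebra generated by the letters of $Q_j$, which is $Q_m$. So $hX^m\cong X^mh'$, and cancellation and minimality give $h'=g_{j-m}$.

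The letter $hfh^{-1}$ has a position $r$ with $0<r<m$, and so $hgh^{-1}=g_r$. Moving this relation across $X^m$ gives $g_{j-m}g_{-m}g_{j-m}=g_{r-m}$. This contradicts \eqref{eq:indep}.

\emph{Step 2.} By symmetry assume $m'\le m$. The mirror image of Step 1 gives $a>m'$, so $g_{-m'}$ commutes with $f$. Put $\cP=\cA_{-m'}$, $x=f_{-m'}$ and $w_l=X^lf$ for $0\le l\le b$.

Each $w_l$ is left $\cB$-free, since otherwise $g'X^l\cong X^lg$. The stabiliser of $w_l$ is $\{\one,g_l\}$, and $w_lg_{-m'}\cong g_{l-m'}w_l$. So by \eqref{eq:indep},
\begin{equation}\label{eq:only}
g'w_l\cong w_lg_{-m'}\quad\text{only if}\quad l=m'-1.
\end{equation}

Now $w_0$ is right $\cP$-free. But $w_i\cong yX^i$ is not, since $x\subset X^{*i}X^i$. Take the least $l$ such that $w_{l+1}$ is not right $\cP$-free. Then $w_l$ is a bridge from $\cB$ to $\cP$. Hence $l=m'-1$, and $X^lxf\cong f'X^lf\cong X^lfx$.

For $r<l$ the object $f'w_rx$ is simple, by freeness and \eqref{eq:only}. So we may cancel $X^l$ to get $xf\cong fx$. Then $x$ is a bridge from $\cA$ to $\cA$, and $xx$ has a half-braiding with $\cA$. Since $g\notin\cP$, Lemma~\ref{lem:bridge}(2) transports $\cP$ one more step. This contradicts the choice of $m'$.
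\end{proof}

\begin{prop}\label{prop:A5}
A pair of type $A_5$ is an equivariant linear pair.
\end{prop}
\begin{proof}
Each $g_n$ normalises $\cA$, and so commutes with $g$. Thus the $g_n$ generate an elementary abelian 2-group $T$ with $TX=XT$.

We have $f'v\cong ufX\cong(\one+g')v$. So $X^*X^j=(2+g')X^{j-1}$ in $K$ for $j>k$. Hence for each $n$ there is a sum $\theta_n$ of elements of $T$ such that $(Q_n-\theta_n)v^N=0$ for large $N$. Since $v$ commutes with $v^*$, this gives $Q_nv=\theta_nv$. By Lemma~\ref{lem:gen}(3), the simple objects of degree $k$ are therefore the $hv$ with $h\in T$. It follows that $\cD$ is integral, $\Inv\cD=T$, and $d(\cD)=3^k|T|$. So $\cD$ and $\cZ(\cD)$ are solvable \cite[Theorem 1.6]{ENO2}.

We claim that $\Inv\cZ(\cD)$ is Tannakian and maps isomorphically onto $T$. The map is injective by Lemma~\ref{lem:gen}(2). Let $H$ be the set of invertible objects of twist 1 in $\Ad\cZ(\cD)$. This category is the centraliser of $\Inv\cZ(\cD)$, so $H$ is a $\gamma$-invariant Tannakian subgroup.

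The group $H$ is non-trivial. If $\Ad\cZ(\cD)$ is pointed, then it is symmetric of dimension at least 4, so $H\neq 1$. If it is not pointed, we use that a non-pointed, integral, solvable braided fusion category has a non-trivial Tannakian subcategory \cite[Theorem 3.1]{Nat}. The corresponding group is solvable, so it has a non-trivial character.

If $g$ lies in the image of $H$, then this image is $T$ and the claim holds. Otherwise the quotient by $H$ is again of type $A_5$, with group $T/H$. By induction, the pointed part of its centre is Tannakian of order $|T/H|$. Its preimage in $\cZ(\cD)$ is Tannakian of dimension $|T|$, and maps onto $\langle T\rangle$. So this map is an equivalence, which proves the claim.

Write $\Inv\cZ(\cD)=\Rep(G)$ and de-equivariantize. The object $f$ splits, so we get a pair of type $D_4$. It is linear by Proposition~\ref{prop:linear}, and it carries an action of $G$ that is normalised by $\gamma$. The group $G$ acts on the stabiliser of $X$ by the character $g$. The translates of this character generate $T$, so $G$ acts faithfully on $V$. Equivariantizing recovers $(\cD,\cM)$.
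\end{proof}

\section{Classification of pairs of type $E_6$}\label{sec:E6}

Now $d=2\cos(\pi/12)$ and $d^2=1+\sqrt2d$. The simple objects of $\cA$ are $\one,g,f$, and those of $\cA X$ are $X,gX,\sigma$. We have
\[ff=\one+g+2f,\qquad \sigma\sigma^*=\one+g,\qquad X\sigma^*=f.\]
Since $Q(2+g-f)=1$, the element $X$ is invertible in $K$. Let $\alpha$ be conjugation by $X$.

\subsection*{A Coxeter group}

\begin{lemma}\label{lem:torus}
The chain $(g_n)$ is infinite. It generates an elementary abelian 2-group $T$ with $TX=XT$ and $T\sigma=\sigma T$.
\end{lemma}
\begin{proof}
The object $\sigma$ is the only summand of $XX^*X$ of dimension $\sqrt2$. So $g_{n+1}\sigma\cong\sigma g_n$. Hence every $g_n$ lies in the pair generated by $\sigma$, and the $g_n$ commute by Proposition~\ref{prop:linear}.

Suppose that $h=g_b$ does not normalise $\cB$, and put $\cP=h\cB h^{-1}$. Let $r$ be the period of $g$ under $\alpha$. Since $g$ is a polynomial in $Q$, it commutes with $v$, and so $r\le k$.

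Now $h$ commutes with $X^r$, so $hf'h^{-1}\subset X^{*r}X^r$. Take the least $l$ such that $X^{l+1}$ is not right $\cP$-free. Then $l<r$, and $X^l$ is a bridge from $\cB$ to $\cP$. Both copies contain $g'$, so $g'$ commutes with $X^l$. Thus $l=0$ and $\cP=\cB$, a contradiction.
\end{proof}

Let $e=|T|^{-1}\sum_{h\in T}h\in K\otimes\mathbb R$. For a simple object $z$ with stabiliser $T_z\le T$, put $[z]=ez/\sqrt{|T_z|}$. These elements are indexed by the $T$-orbits of simple objects. They form an orthonormal basis of $e(K\otimes\mathbb R)$ for the form $|T|\langle\cdot,\cdot\rangle$. Put
\[S=e\sigma/\sqrt2,\qquad a_i=S^i[f]S^{-i}.\]
Then $S$ is unitary, $eX=a_0S$, and $a_i$ is self-adjoint with $a_i^2=1+\sqrt2a_i$.

\begin{lemma}\label{lem:cox}
The distinct $a_i$ are the generators of the Hecke algebra of a Coxeter group $W$. Identifying $W$ with the standard basis, the basis elements $[z]$ of degree $n$ are exactly the $wS^n$ with $w\in W$.
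\end{lemma}
\begin{proof}
Multiplication by $S$ is orthogonal and non-negative, so it permutes the basis. Suppose that $Xz$ has $r\ge1$ summands in the orbit of $z'$. It is stabilised by a group of order $|T_z|$, so $r\ge|T_z|/|T_{z'}|$. Hence the coefficient $r\sqrt{|T_{z'}|/|T_z|}$ of $[z']$ in $X[z]$ is at least 1. So all non-zero coefficients in a product of the $a_i$ are at least 1. Such a product is therefore a basis element exactly when it has norm 1. In that case we call the word reduced. Let $W$ be the set of values of reduced words. The length of an element of $W$ is determined by its dimension.

Since $\|ay\|^2=\|y\|^2+\sqrt2(ay,y)$, consecutive subwords of a reduced word are reduced. If $y$, $ay$ and $yb$ are reduced, then $\|ayb\|^2=1+2(ay,yb)$. So either $ayb$ is reduced or $ay=yb$. This gives the exchange condition: if $b_1\cdots b_r$ is reduced and $ab_1\cdots b_r$ is not, then $ab_1\cdots b_{j-1}=b_1\cdots b_j$ for some $j$.

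Hence each generator $a$ splits $W$ into pairs $\{y,ay\}$, and so defines an involution of $W$. There are similar involutions on the right. A left and a right involution commute, because each of their joint orbits is $\{y,ay,yb,ayb\}$ or $\{y,ay=yb\}$, where $y$ is a shortest element. So the left involutions generate a group that acts simply transitively on $W$. It satisfies the exchange condition, and is therefore a Coxeter group \cite[IV.1.6]{Bou}. The last claim holds because $X$ generates the pair.
\end{proof}

We call $w$ the \emph{label} of $z$ when $[z]=wS^n$. Suppose that an object $Z$ is a sum of $r$ simple objects with label $w$. Then $eZ=cwS^n$, with \emph{coefficient} $c=r\sqrt{|T_z|}$. So $Z$ is simple if $c$ is $1$ or $\sqrt2$. If $c=2$, then either $Z$ is simple with stabiliser of order 4, or it is a sum of two simple objects with trivial stabiliser.

\begin{lemma}\label{lem:commute}
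Let $x$ and $y$ be letters whose labels are generators of $W$. If the labels are equal then $x\cong y$, and if they commute then $xy\cong yx$.
\end{lemma}
\begin{proof}
If $y\cong hx$ with $h\in T$, then $y^*y\cong x^*x$, and so $x\cong y$. In particular $T$ commutes with $x$ and with $y$.

Now let the labels be distinct and commuting. If the two copies have different involutions, then $xy$ and $yx$ are simple. Otherwise each is a sum of two simple objects exchanged by the common involution. Either way $xy\cong hyx$ for some $h\in T$. Then $x$ commutes with $yy$, which is $2y$ plus elements of $T$. So $x$ commutes with $y$.
\end{proof}

\subsection*{The dihedral case}

We call the pair \emph{dihedral} if $a_{i+2}=a_i$ and the Coxeter exponent $n$ of $a_0,a_1$ is at least 3.

\begin{prop}\label{prop:dihedral}
For a dihedral pair $n=3$. Moreover $T=\langle g,g'\rangle$ has order 4, and it stabilises a simple object.
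\end{prop}
\begin{proof}
\emph{Step 1: $n\in\{3,4,6\}$.} The Hecke algebra has parameter $q=d^2$, and $q+q^{-1}=4$. By \cite[Theorem 8.3.4]{GP}, its reflection representation gives $\cD$ the formal codegree
\[n|T|\,\frac{4-2\cos(2\pi/n)}{2-2\cos(2\pi/n)}.\]
Formal codegrees lie in the field generated by the dimensions \cite[Corollary 2.15]{O2}. That field is $\mathbb Q(\sqrt3)$, because a summand of a power of $Q_j$ has its dimension in $\mathbb Q(d^2)$. So $n\in\{3,4,6,12\}$. Formal codegrees also generate Galois invariant ideals \cite[Theorem 1.2]{O1}. This excludes $n=12$, since $4\pm\sqrt3$ generate different primes above 13.

\emph{Step 2: four idempotents.} Put $t=d^{-2}=2-\sqrt3$, so that $(1-t)^2=2t$. Write $x_i=a_{i-1}$, so that $eX^N=x_1\cdots x_NS^N$. Let $\Delta$ be the longest element of $W$, and put
\[\lambda=x_2\cdots x_n,\qquad\lambda'=x_3\cdots x_{n+1},\qquad\mu=x_2\cdots x_{n-1}.\]
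Then $X^n$ is simple, and
\[x_1\cdots x_{n+1}=\sqrt2\Delta+\lambda,\qquad x_1\cdots x_{n+2}=2\Delta+\sqrt2\lambda+\sqrt2\lambda'+\mu .\]

Let $p\in\End(X^{n+1})$ be the projection onto the summand $Z_\lambda$ with label $\lambda$. Let $p_j\in\End(X^N)$ be $p$ placed on strands $j,\dots,j+n$. The normalised partial trace of $p$ over its last strand is $t$. Since $X^*Z_\lambda\cong X^n$, the other summand of $X^{n+1}$ is $fZ_\lambda$. So the range of $1-p_j$ is stabilised by $g_{j-1}$.

On $n+2$ strands the ranges of $p_1$ and $p_2$ are $\sqrt2\lambda+\mu$ and $\sqrt2\lambda'+\mu$. So both are projections onto sets of labels, and they commute.

On $n+3$ strands the ranges of $p_1(1-p_2)$ and $p_3(1-p_2)$ are both $\sqrt2\Delta$, so they are simple. Taking traces gives $p_1(1-p_2)p_3p_1=tp_1(1-p_2)$, and the same with $p_1$ and $p_3$ exchanged.

Now take $n+4$ strands. A \emph{block} is a space $\Hom(Z,X^{n+4})$, with $Z$ simple of label $\Delta$. The ranges of $p_1p_2$, $p_2p_3$ and $p_3p_4$ are
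\[\mu x_{n+3}x_{n+4},\qquad x_1(x_3\cdots x_n)x_{n+4},\qquad x_1x_2(x_4\cdots x_{n+1}).\]
Each is a non-reduced word of length $n$, so it does not involve $\Delta$. Hence on every block
\begin{equation}\label{eq:TL}
p_jp_{j\pm1}=0,\qquad p_jp_{j\pm2}p_j=tp_j .
\end{equation}
The coefficient of $\Delta$ is 2 in the range of each $p_j$, and it is 4 in the range of $\Pi=(1-p_2)(1-p_3)$.

The ranges of $p_1(1-p_2)$ and $(1-p_3)p_4$ are $2\Delta+\sqrt2\lambda'$ and $2\Delta+\sqrt2\lambda$. So only the label $\Delta$ contributes to the normalised trace of their product, which is $t^2(1-t)^2$. The $\Delta$-part of $p_1$ has normalised trace $2t^2=t(1-t)^2$. Therefore
\begin{equation}\label{eq:avg}
\sum_{\rm blocks}\Tr(p_1p_4)=t\sum_{\rm blocks}\Tr(p_1).
\end{equation}

\emph{Step 3: there is a block of dimension at most 4 on which $p_1,\dots,p_4$ have rank one, and $\Tr(p_1p_4)$ is $t$ or $(1-t)^2$.} There are three cases.

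(i) The objects $Z$ have stabiliser of order 4. Then each $p_j$ has total rank one. By \eqref{eq:TL} and \eqref{eq:avg} they all live on the same block, and $\Tr(p_1p_4)=t$.

In the remaining cases the stabilisers are trivial, and each $p_j$ has total rank two. On the blocks $p_2=p_2(1-p_1)=p_2(1-p_3)$. So its range there is stabilised by both $g_0$ and $g_2$. Hence $g_0=g_2$ and $T=\langle g_0,g_1\rangle$.

(ii) $g_0\ne g_1$. There are four blocks, and $\Pi$ has rank one on each. The idempotents $p_1,p_3$ live on a coset of $\langle g_1\rangle$, and $p_2,p_4$ live on a coset of $\langle g_0\rangle$. These cosets meet in one block. On it $\Tr(p_1p_4)=2t=(1-t)^2$, by \eqref{eq:avg}.

(iii) $T=\langle g\rangle$. There are two blocks, each of dimension 4, and each $p_j$ has rank one on both. Consider the $\Z_2$-graded algebras
\[\End(\sigma^*X^N)=\End(X^N)\oplus\Hom(X^N,gX^N).\]
Strands can be added on either side, because $X$ is a bridge from $\langle g\rangle$ to itself. On $n+1$ and on $n+3$ strands, the simple object with label $\Delta$ is stabilised by $g$. So there the $\Delta$-part of the algebra has an odd central involution. Let $\eta_2,\eta_3$ be these elements on the $n+1$ strands starting at 2 and at 3. Let $\theta_1,\theta_2$ be those on the $n+3$ strands starting at 1 and at 2. Each $\eta_i$ commutes with each $\theta_j$.

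Two odd involutions in $M_{1|1}(\mathbb C)$ anticommute when their product has trace zero. The $\Delta$-part on strands $2,\dots,n+3$ is $M_{1|1}(\mathbb C)$, with unit $\Pi$. The partial trace of $\eta_3$ vanishes, since $X^n$ has no odd endomorphisms. So $\eta_2$ and $\eta_3$ anticommute under $\Pi$.

The corner cut out by $\Pi$ in the $\Delta$-part on $n+4$ strands is $M_{2|2}(\mathbb C)$. In it, $\theta_1$ and $\theta_2$ are odd involutions in the commutant of $\eta_2,\eta_3$, which is again $M_{1|1}(\mathbb C)$. The product $\theta_1\theta_2$ is supported on the label $\Delta$, as in Step 2. The partial trace of $\theta_2$ is odd and central on strands $2,\dots,n+3$, so $\Pi$ kills it. Thus $\tr(\Pi\theta_1\theta_2)=0$, and $\theta_1,\theta_2$ anticommute in this corner.

It follows that $\eta_2\theta_1$ and $\eta_3\theta_2$ are commuting even involutions. Both anticommute with $\eta_2\eta_3$. So on the two-dimensional range of $\Pi$ in each block, they are non-scalar and have the same eigenlines. There $\Pi p_1\Pi$ and $\Pi p_4\Pi$ have rank one and trace $1-t$. They commute with $\eta_2\theta_1$ and $\eta_3\theta_2$ respectively. Hence $\Tr(p_1p_4)=\Tr(p_1\Pi p_4\Pi)$ is $0$ or $(1-t)^2$. By \eqref{eq:avg} the second value occurs.

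\emph{Step 4: rotation.} Each $Z$ equals $Z_0X^{*n}$, with $Z_0$ simple of label 1 and degree $2n+4$. So its block is $\Hom(Z_0,X^{2n+4})$, on which $p_1,\dots,p_{n+4}$ act. Since $S^2$ commutes with the $a_i$, the simple objects $X^*Z_0$ and $Z_0X^*$ lie in one orbit. Say $X^*Z_0\cong Z_0'X^*$. Frobenius reciprocity then gives an isomorphism from the block of $Z_0$ to the block of $Z_0'$, carrying $p_{j+1}$ to $p_j$. In particular \eqref{eq:TL} holds for all $j$.

Cut $X^{2n+4}$ into two equal halves. A morphism from $Z_0$ only meets summands whose two halves have mutually inverse labels. On a block, $p_1=p_1(1-p_2)$ selects the label $\lambda$ in the first half. Likewise $p_{n+3}$ selects $x_{n+4}\cdots x_{2n+2}=\lambda^{-1}$ in the second half. Hence
\[p_{n+3}=p_1.\]

If $n=3$, this gives $\Tr(p_1p_4)=\Tr(p_6p_4)=t$, so we are in case (i). Then $Z$ is stabilised by $g_0$, $g_1$ and $g_2$. These generate $T$, because $g_3=g_0$. So $|T|=4$, and $\alpha$ has order 3 on $T$, whence $g\neq g'$.

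\emph{Step 5: $n$ is not 4 or 6.} Suppose that it is. Rotation preserves the block found in Step 3. In cases (i) and (ii), it is the only block on which $p_1$ and $p_2$ are both non-zero. In case (iii), $\sigma^2$ has an invertible summand $h$, which commutes with $X$ up to $g$. So $Z_0\in\{h^{n+2},gh^{n+2}\}$ commutes with $X$, as $n$ is even.

Thus $p_{j+1}=Rp_jR^{-1}$ for an operator $R$ on this block. Write $p_1=\xi\otimes\psi$, and rescale $R$ so that $R^{n+2}\xi=\xi$. The function $c_j=\psi(R^j\xi)$ on $\Z_{n+2}$ satisfies
\[c_0=1,\qquad c_{\pm1}=0,\qquad c_2c_{-2}=t,\qquad c_3c_{-3}=\Tr(p_1p_4).\]
Its Fourier transform $\hat c(\omega)=\sum_jc_j\omega^j$ is non-zero at no more than four points.

Suppose that $c_3c_{-3}=(1-t)^2$. The matrix $(c_{j-i})_{1\le i,j\le4}$ has determinant $(1-t)^2-c_3c_{-3}=0$, so $\hat c$ is non-zero at no more than three points. Hence
\[c_{j+3}=e_1c_{j+2}-e_2c_{j+1}+e_3c_j,\]
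where the $e_i$ are the elementary symmetric functions of three $(n+2)$-th roots of unity. Taking $j=-1$ and $j=-2$ gives $t=e_1e_2/e_3$. But $\sqrt3$ lies in neither $\mathbb Q(\zeta_6)$ nor $\mathbb Q(\zeta_8)$.

So $c_3c_{-3}=t$. Write $\hat c(\pm\omega)=M\pm N$, where $M$ and $N^2$ are functions of $\zeta=\omega^2$.

For $n=4$ we have $N^2=t$. The three values of $M$ have sum 3, and their squares have sum $3+6t$. At least two of them have square $t$. So they are $(s,s,3-2s)$ or $(s,-s,3)$, with $s^2=t$. These give $t=1/4$ and $t=3/2$, both of which are false.

For $n=6$ we have $\zeta^4=1$, and
\[M=1+c_2\zeta+c_4\zeta^2+c_6\zeta^3,\qquad N^2=2t+c_5^2\zeta+c_3^2\zeta^3.\]
The function $\hat c$ has at least four zeros. Suppose first that $M^2=N^2$ for every $\zeta$. Comparing coefficients gives
\[c_4^2=-1,\qquad c_2^2+c_6^2=-2c_4,\qquad c_5^2=2(c_2+c_4c_6),\qquad c_3^2=2(c_6+c_4c_2).\]
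Multiplying the last two equations gives $t^2=8$, which is false.

So $M=N=0$ at some $\zeta_0$. Let $M_r,N_r$ be the values at $i^r\zeta_0$. Then $N_1^2=N_3^2=2t$ and $N_2^2=4t$. Also
\[M_1+M_2+M_3=4,\qquad M_2^2+(M_3-M_1)^2=16t,\]
and $M_r^2=N_r^2$ for at least two of $r=1,2,3$. If these are $1$ and $3$, then every $M_r$ is real, and $M_2^2\ge(4-2\sqrt{2t})^2>16t$. So by symmetry they are $1$ and $2$. Then $|M_3-M_1|=\sqrt{12t}\approx1.79$. On the other hand $M_3-M_1=4\pm2\sqrt t\pm2\sqrt{2t}$, which is either approximately $1.50$ or greater than 3. This is the final contradiction.
\end{proof}

\subsection*{Reduction to the dihedral case}

\begin{prop}\label{prop:E6}
A pair of type $E_6$ is a pointed quotient of a wreath power of an $ADE$ pair or of a dihedral pair.
\end{prop}
\begin{proof}
The group $W$ is finite, so its diagram is a forest. Conjugation by $S$ permutes the vertices cyclically. So the diagram either has no edges or is a perfect matching. Let $m$ be its number of components. The components are the sets $\{a_i:i\equiv j\bmod m\}$. Let $\cR_j\subseteq\cD$ be spanned by the simple objects whose labels lie in the corresponding factor of $W$.

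From $eX=a_0S$ we see that $X$ is a bridge from $\cR_{j+1}$ to $\cR_j$ for $0\le j\le m-2$, and that $X^*\cR_0X=\cR_{m-1}$. So $(\cR_0,\cR_0X)$ is a pair. Let $(\cE_0,\cE_0X)$ be the pair that $X$ generates inside it, and let $\cE_j\subseteq\cR_j$ be the transports of $\cE_0$.

In this new pair, the role of $f'$ is played by a letter $f''\in\cR_0$ with label $a_{-m}$. If the diagram has no edges, then $f''\cong f$ by Lemma~\ref{lem:commute}, and so $\cE_0=\cA$. Otherwise $f$ and $f''$ do not commute. By Lemma~\ref{lem:commute} and the first paragraph, the new pair is then dihedral. By Proposition~\ref{prop:dihedral} we get $\cE_0=\langle f,f''\rangle$.

Condition (a) of Proposition~\ref{prop:wreath} is clear from the labels. For (b), write $\one+f''=X''X''^*$ in the Morita context of this algebra in $\cD$. The letter $x$ of any generating copy of $\cP_j$ commutes with $f''$, by Lemma~\ref{lem:commute}. So the integral class $X''^{-1}xX''$ has norm 1 and positive dimension, and is therefore a simple object. Lemma~\ref{lem:bridge}(2) applies equally in this Morita context, and shows that $X''$ is a bridge from $\cP_j$. This gives (b).

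The quotient is pointed, because a product of labels from different factors of $W$ is trivial only if each of them is trivial.
\end{proof}

\section{Existence and uniqueness of the dihedral pair}\label{sec:X}

A dihedral pair acts on its own $T$-orbits. We first show that such an action is rigid. We then build one from $E_6$, and use rigidity to show that it generates a category with simple unit.

\subsection*{Hexagonal systems}

The category $\Vect(\Z_2^2)$ has six indecomposable module categories, one for each Lagrangian subspace of hyperbolic $\mathbb F_2^4$. Join two of them when the subspaces meet in a line. This gives the graph $K_{3,3}$, and the Brauer-Picard group $O_4^+(2)$ induces all 72 of its automorphisms \cite{ENO3}. Label the vertices by \emph{states} $j\in\Z_6$, so that adjacency means opposite parity.

Let $\cK=\bigoplus\cK_{jj'}$ be the multifusion category of module functors, with products read from left to right. Up to equivalence it does not depend on the labelling. The category $\cK_{jj'}$ has four invertible objects if $j=j'$, two simple objects of dimension $\sqrt2$ if $j$ and $j'$ are adjacent, and one simple object of dimension 2 otherwise.

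Choose a simple object $\sigma_{jj'}\in\cK_{jj'}$ for each ordered adjacent pair. For $i\in\Z_6$ put
\[X_i=\one+\sigma_{i-1,i}+\sigma_{i-2,i+1}+\sigma_{i-3,i+2}.\]
We view $X_i$ as the step from time $i-1$ to time $i$. Give state $j$ at time $i$ the weight $d^{-|i-j|}$, where $|\cdot|$ is distance in $\Z_6$. These weights define the unique pivotal structure on $X_i$ for which both loops equal $d$. They also define a rotation invariant trace. The trace of the identity of a path is its dimension times the weights of its two ends.

\begin{dfn}
A \emph{hexagonal system} is such a choice of the $\sigma_{jj'}$, together with morphisms $\nu:\one\to X_1\cdots X_6$ and $\nu':X_1\cdots X_6\to\one$. We require that for each $i$ their rotations are mutually inverse isomorphisms between $X_{i+1}X_{i+2}X_{i+3}$ and $(X_{i+4}X_{i+5}X_{i+6})^*$. We call this the \emph{cut} at $i$.
\end{dfn}

The morphisms $\nu$ and $\nu'$ have one component for each closed path. Up to rotation the closed paths are:
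\begin{enumerate}
\item[(0)] the six constant paths;
\item[(1)] the six paths $\sigma_{j,j+1}\sigma_{j+1,j}$;
\item[(2)] the three paths $\sigma_{j,j+3}\sigma_{j+3,j}$;
\item[(3)] the six paths $\sigma_{j,j+1}\sigma_{j+1,j+2}\sigma_{j+2,j+3}\sigma_{j+3,j}$;
\item[(4)] the path $\sigma_{01}\sigma_{12}\sigma_{23}\sigma_{34}\sigma_{45}\sigma_{50}$.
\end{enumerate}

In $X_1X_2X_3$ there are two paths from state 0 to state 3. One is $\sigma_{03}$. The other is $\sigma_{01}\sigma_{12}\sigma_{23}$, which is the sum of the two simple objects of $\cK_{03}$. Every other path is simple and is determined by its ends. So at each cut $\nu$ consists of non-zero scalars and one $2\times2$ matrix $U$. The entries $U_{11},U_{12},U_{21},U_{22}$ come from closed paths of types $(2),(3),(3),(4)$.

Each closed path of type (0)--(3) gives one of the non-zero scalars at some cut. In particular its component is a non-zero vector in a one-dimensional space, and $\sigma_{j'j}\cong\sigma_{jj'}^*$.

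The component of type (4) lies in a two-dimensional space $H$. Let $J_i$ be the involution of $H$ that is $+1$ on the summand $\sigma_{i,i+3}$ of $\sigma_{i,i+1}\sigma_{i+1,i+2}\sigma_{i+2,i+3}$, and $-1$ on the other summand. Then $J_{i+3}=J_i$.

The space $H$ is the multiplicity space of the isotypic object $\sigma_{01}\sigma_{12}\sigma_{23}\sigma_{34}$. The partial trace of $J_1$ over $\sigma_{34}$ is zero, because $\sigma_{12}\sigma_{23}$ is simple. So $\Tr(J_0J_1)=0$. By symmetry $J_0,J_1,J_2$ pairwise anticommute. Hence $\epsilon=J_0J_1J_2$ is a scalar, equal to $\pm\sqrt{-1}$.

\begin{lemma}\label{lem:rigid}
Two hexagonal systems with the same $\epsilon$ are equivalent. In particular, every system is equivalent to its shift, obtained by adding 1 to all times and states.
\end{lemma}
\begin{proof}
For each of the nine edges of $K_{3,3}$ there are two choices of $\sigma$. The three edges at a state $j$ have different stabilisers, since $\sigma_{j'j}\sigma_{jj''}$ is simple. So conjugation by a non-trivial invertible object of $\cK_{jj}$ changes exactly two of the three choices. The choices therefore form at most two classes, according to parity. Changing $\sigma_{03}$ alone negates $J_0$, and hence $\epsilon$. So we may assume that the two systems have the same objects $X_i$.

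For a closed path, the trace pairing of the components of $\nu'$ and $\nu$ does not depend on the cut. For $\sigma_{03}\sigma_{30}$ it is $\sqrt2\,t$ at the cut 1, where $t=d^{-2}$. At the cut 0 it is $\sqrt2\,U_{11}(U^{-1})_{11}$. Hence
\begin{equation}\label{eq:cross}
U_{11}(U^{-1})_{11}=U_{22}(U^{-1})_{22}=U_{11}U_{22}/\det U=t.
\end{equation}

Let $\Omega\in\End(H)$ be the rank one idempotent formed from the components of type (4) of $\nu$ and $\nu'$. By \eqref{eq:cross}, its diagonal entries on the two eigenlines of $J_0$ are in the ratio $t:1$. The same holds at the other cuts. So $\Tr(\Omega J_i)=(t-1)/(t+1)=-1/\sqrt3$, and
\[\Omega=\tfrac12\big(1-(J_0+J_1+J_2)/\sqrt3\big).\]
Thus the two morphisms $\nu$ are proportional on every closed path.

We now make all the ratios equal to 1 by rescaling summands of the $X_i$. Rescale $\sigma_{01}$ to deal with type (4). Then rescale the six $\sigma_{j+3,j}$ to deal with type (3). By \eqref{eq:cross}, the ratios of type (2) are then 1. Rescale the $\sigma_{j+1,j}$, which occur only in type (1). Finally rescale $\one_j\subset X_{j+3}$, which occurs only in a constant path. The morphism $\nu'$ is determined by $\nu$.

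Shifting permutes $J_0,J_1,J_2$ cyclically, so it preserves $\epsilon$.
\end{proof}

\subsection*{A system built from $E_6$}

Take the unitary category $\Ad(E_6)\boxtimes\Vect(\Z_2)=\Vect(\Z_2^2)\oplus\cN$. Since $f=X\sigma^*$, the bimodule $\cN$ is a product of invertible bimodules. It is self-dual and has two simple objects. So it acts on $K_{3,3}$ as an involution $s$ that exchanges the two sides. Choose the labels so that $s(2r)=2r+1$.

Induce the six module categories to $\Ad(E_6)\boxtimes\Vect(\Z_2)$. The module functors between them form a unitary multifusion category $\widehat\cK$, with
\[\widehat\cK_{jj'}=\cK_{jj'}\oplus\cN_{jj'}.\]
Here $\cN_{jj'}$ is a copy of $\cK_{j,sj'}$ with all dimensions multiplied by $d$.

For even $j$, choose $y_j\in\cN_{j,j+1}$ of dimension $d$, and choose $\sigma_{j+1,j+2}$. The objects $y_j$ have trivial stabilisers. So multiplication by $y_{j+2}^*$ is a bijection from the simple objects of $\cK_{j,j+3}$ to those of $\cN_{j,j+2}$. We define $\sigma_{j+3,j}$ by
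\[y_j\sigma_{j+1,j+2}\cong\sigma_{j+3,j}^*\,y_{j+2}^*.\]
Then $y_j\sigma_{j+1,j+2}y_{j+2}$ is the sum of $\sigma^*_{j+3,j}$ and the unique simple object of $\cN_{j,j+3}$, which has dimension $2d$. Put
\[Y_i=\begin{cases}\one_{i-2}+\one_{i+1}+\sigma_{i-2,i+1}+y_{i-1}&\text{for $i$ odd},\\ \one_{i-1}+\one_i+\sigma_{i-1,i}+y_{i+2}^*&\text{for $i$ even}.\end{cases}\]
Only three states occur at each time. With the same weights as before, both loops of $Y_i$ equal $d$.

There are seven closed paths in $Y_1\cdots Y_6$. Three have the form $yy^*$, three have the form $y\sigma y\sigma$, and one has the form $(y\sigma)^3$. At the cut 0 they split as follows.
\begin{center}
\begin{tabular}{c|c|c|c|c}
\toprule
ends & in $Y_1Y_2Y_3$ & in $Y_4Y_5Y_6$ & weights $\times$ dimension & form\\
\midrule
$0,1$ & $y_0$ & $y_0^*$ & $d^{-2}\cdot d$ & $yy^*$\\
$2,3$ & $y_2$ & $y_2^*$ & $d^{-2}\cdot d$ & $yy^*$\\
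$5,4$ & $y_4^*$ & $y_4$ & $d^{-2}\cdot d$ & $yy^*$\\
$0,4$ & $y_0\sigma_{14}$ & $y_4\sigma_{50}$ & $d^{-1}\cdot\sqrt2d$ & $y\sigma y\sigma$\\
$5,3$ & $\sigma_{52}y_2$ & $\sigma_{34}y_4$ & $d^{-1}\cdot\sqrt2d$ & $y\sigma y\sigma$\\
$0,3$ & $y_0\sigma_{12}y_2$ & $\sigma_{30}$ & $1\cdot\sqrt2$ & $y\sigma y\sigma$\\
$0,3$ & $y_0\sigma_{12}y_2$ & $\sigma_{34}y_4\sigma_{50}$ & $1\cdot2d$ & $(y\sigma)^3$\\
\bottomrule
\end{tabular}
\end{center}

The table lists every path in either half. The objects in the third column are simple and pairwise non-isomorphic. Their duals are exactly the simple summands of $Y_1Y_2Y_3$, each occurring once. So every closed path has a one-dimensional space of invariant vectors. A morphism $\nu:\one\to Y_1\cdots Y_6$ is unitary at this cut exactly when its components have the squared norms shown in the fourth column.

These norms are $1/d$, $\sqrt2$ and $2d$, and they depend only on the form of the path. The cuts 2 and 4 give the same table with shifted indices, and the odd cuts are their reverses. So there is a $\nu$ that is unitary at every cut. Put $\nu'=\nu^*$.

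Now restrict the induced modules to $\Vect(\Z_2^2)$. The $j$-th one splits into the original module and its product with $\cN$. Call the latter state $j$ and the former state $sj$. Then $\sigma_{jj'}$ restricts to $\sigma_{jj'}+\sigma_{sj,sj'}$. An object $y$ or $y^*$ going from $j$ to $sj$ restricts to an equivalence on each of these two states, plus an object $\sigma_{j,sj}$. The composite of the six equivalences at a state is trivialised by $\nu$, so we may take them to be identities. Then $Y_i$ restricts to $X_i$. We have proved the following.

\begin{lemma}\label{lem:system}
There is a unitary hexagonal system in which every closed diagram in $\nu$ and $\nu'$ takes the same value on the states $2r$ and $2r+1$.
\end{lemma}

Complex conjugation gives such a system with the other value of $\epsilon$.

\subsection*{The dihedral pair}

In any hexagonal system, join $\nu$ to $\nu'$ along two strands and divide by $d$. This gives an idempotent $p$ on any four consecutive $X_i$, whose range has dimension $d^2$.

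Consider oriented planar diagrams with one generator $p\in\End(X^4)$. Such a diagram can be evaluated in the system once we choose a time for its leftmost region. By Lemma~\ref{lem:rigid}, the linear relations among these evaluations depend only on $\epsilon$, and not on the time. Let $\widetilde\cX_\epsilon$ be the additive and idempotent completion of the category of diagrams modulo these relations. It is rigid and $\Z$-graded.

\begin{prop}\label{prop:exist}
The category $\widetilde\cX_\epsilon$ is unitary, and it is the graded category of a dihedral pair.
\end{prop}
\begin{proof}
We use the system of Lemma~\ref{lem:system} or its conjugate. Let $c_i(j)$ be the value of a closed diagram at time $i$ and state $j$. Then $c_i(2r)=c_i(2r+1)$. By Lemma~\ref{lem:rigid}, also $c_{i+1}(j+1)=c_i(j)$. So $c$ is constant. Hence $\widetilde\cX_\epsilon$ is a unitary tensor category with simple unit, and $X$ has dimension $d$. The type of $X$ is therefore $A_{11}$ or $E_6$.

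Since closed diagrams are scalars, a morphism is determined by its action on the paths that start at any one state. There is only one path in $X_1X_2X_3$ starting at state 3, so $X^3$ is simple. The idempotent $p$ shows that $X^4$ is not simple.

At time 0 we have $f=X_1X_1^*-\one$ and $f'=X_0^*X_0-\one$. Starting at state 3, the product $ff'$ leads only to state 1, while $f'f$ leads only to state 5. So $ff'\not\cong f'f$.

It remains to prove finiteness. Subsection~\ref{sub:bridges} and Corollary~\ref{cor:steps} use the finiteness of $\cD$ only to know that some power of $X$ is not simple, so they apply here. In type $A_{11}$, Corollary~\ref{cor:steps} would make $f'$ commute with $f$. So the type is $E_6$, and $k=3$.

We need a substitute for Lemma~\ref{lem:torus}. The object $g$ commutes with $X^3$. As in that lemma, $X^l$ is a bridge from $\cB$ to $g\cB g$ for some $l\le2$.
\begin{itemize}
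\item If $l=2$, then $gf'g=\alpha^{-2}(f')=f$, and so $f'=f$.
\item If $l=1$, then $f'Q=Xgf'gX^*$ is self-dual, and so $f'$ commutes with $f$.
\end{itemize}
Hence $l=0$, and $g$ normalises $\cB$. So $g_1=\alpha(g)$ is an invertible object, and $g$ commutes with $g'$. As $\alpha^3(g)=g$, the conclusion of Lemma~\ref{lem:torus} holds with $T=\langle g_{-1},g_0,g_1\rangle$.

Lemmas~\ref{lem:cox} and~\ref{lem:commute} do not use finiteness either. The bridge $X^2$ gives an equality of reduced words $a_{-1}a_0a_1=a_0a_1a_2$. Consecutive $a_i$ do not commute, by Lemma~\ref{lem:commute}. So this equality is a braid relation. Thus $a_{i+2}=a_i$ and $W=S_3$, and each degree has finitely many simple objects.
\end{proof}

\begin{prop}\label{prop:unique}
The graded category of any dihedral pair is equivalent to $\widetilde\cX_\epsilon$ for some $\epsilon$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:dihedral}, we have $W=S_3$ and $T\cong\Z_2^2$. The associator on $T$ is trivial, since $T$ stabilises a simple object. The label 1 occurs in $X^6$ with coefficient 1. So $X^6$ has a unique invertible summand $h$. Rotating as in Step 4 of Proposition~\ref{prop:dihedral} shows that $h$ commutes with $X$. We use right multiplication by $h$ to identify the degrees $i$ and $i+6$.

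Each degree is a sum of six orbits, which are left module categories over $\langle T\rangle$. Right multiplication by $X$ is a module functor. On each pair of labels $\{w,wa\}$ it has matrix $\left(\begin{smallmatrix}0&1\\1&\sqrt2\end{smallmatrix}\right)$. The entries 1 are equivalences, and they link the 36 orbits into six cycles. Call the cycle that has label $\Delta$ at time $j$ state $j$. Its label at time $i$ has length $3-|i-j|$. The entries $\sqrt2$ are simple functors, placed exactly as in the definition of $X_i$.

State $j$ contains the orbit of $\sigma^{j+3}$. To see that the six states are inequivalent modules, it suffices to show that $\sigma^r$ has no invertible summand for $0<r<6$. For odd $r$ this holds by dimension. The object $\sigma^2$ is simple because $g\ne g'$. The case $r=4$ follows, since the orbit of $\sigma^6$ contains $h$.

Since $X^3$ is simple, suitable multiples of the maps $h\to X^6$ and $X^6\to h$ are mutually inverse at every cut. In particular they trivialise the composite equivalence around each cycle. We obtain a hexagonal system, in which $p$ is the action of the projection of $X^4$ onto its summand of dimension $d^2$.

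The action of a tensor category on itself is faithful. So we get a faithful dominant tensor functor from $\widetilde\cX_\epsilon$ to our graded category. Every graded piece on either side has dimension $4\sum_{w\in S_3}d^{2\ell(w)}$. Hence the functor is an equivalence.
\end{proof}

\section{A proof of the main classification result}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:X}]
In $\widetilde\cX_\epsilon$ let $h\subset X^6$ be the invertible summand, and choose a unitary $hX\to Xh$. The induced crossing commutes with $p$, because $p$ is an isotypic projection. So it is a half-braiding for $h$. After rescaling by a phase, the self-braiding of $h$ is trivial. Identifying $h$ with $\one$ then gives a unitary $\Z_6$-graded fusion category $\cX$ with the same pair.

Each graded piece is the sum of the six module categories over $\Vect(\Z_2^2)$. So it has rank $4+2+2+2+1+1=12$. In degree zero, the labels of length $0,1,2,3$ carry simple objects of dimensions $1$, $\sqrt2d$, $2d^2$ and $\sqrt2d^3$. These are the stated numbers. Finally $ff'\not\cong f'f$.
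\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $X$ is invertible, then $\Ad(\cC)=\Vect$. Otherwise apply the Galois conjugation of Section~\ref{sec:prelim}. The types other than $E_6$ are covered by Propositions~\ref{prop:linear}, \ref{prop:A4}, \ref{prop:D6}, \ref{prop:generic} and~\ref{prop:A5}. Type $E_6$ is covered by Propositions~\ref{prop:E6} and~\ref{prop:unique}, since complex conjugation exchanges the two values of $\epsilon$.

Conversely, each pair in the table has a generator of dimension less than 2.
\begin{itemize}
\item This is clear for $ADE$ pairs, for $\TT$ pairs and for the pair of $\cX$.
\item If $X$ generates a pair, then $X\boxtimes\one\boxtimes\dots\boxtimes\one$ generates each wreath power, and the image of $X$ generates each quotient.
\item A permutation pair is generated by the generator of $D_6^{\rm odd}$, by the condition on the cycles.
\item In a linear pair every simple $X\in\cM_\gamma$ has dimension $\sqrt p$. It generates a subgroup of $V/L$ whose preimage in $V$ is $\gamma$-invariant. This preimage contains $\sum\gamma^iL=V$.
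\item In an equivariant linear pair, take an equivariant $X$ of dimension $\sqrt3$. The pair it generates contains the characters of $G$ on the lines $\gamma^iL/(\gamma^iL\cap\gamma^{i+1}L)$. These generate $\Rep(G)$, since $G$ acts faithfully on $L$. As $X$ also generates the de-equivariantization, it generates the whole pair.
\end{itemize}
Any cyclic extension of such a pair is a fusion category $\otimes$-generated by that object.
\end{proof}

\end{document}
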